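\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newenvironment{poliabstract}[1]
  {\renewcommand{\abstractname}{#1}\begin{abstract}}{\end{abstract}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sJ}{\mathsf J}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\Gh}{\Gamma^{1/2}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
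\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{From a Hamiltonian lattice to a logarithmic thermal conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{poliabstract}{Abstract}
An $N\times N$ harmonic crystal, whose atoms carry side masses with random eigenfrequencies, is placed between two heat baths. The bulk dynamics is Hamiltonian, conserves momentum and contains no noise. The law of the disorder is explicit and does not depend on $N$. We prove that the stationary thermal conductivity satisfies $c\ln N\le\kappa_N\le C\ln N$, in mean and with probability tending to one. At each frequency the crystal is obtained from a resistor network by eliminating the nodes one after the other, and the energy of the network is a supermartingale along this process. We show that its drift is negligible up to sizes which exceed the mean free path by a fixed power.
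\end{poliabstract}

\begin{poliabstract}{R\'esum\'e}
Un cristal harmonique de taille $N\times N$, dont les atomes portent des masses lat\'erales de fr\'equences propres al\'eatoires, est plac\'e entre deux thermostats. Dans le volume, la dynamique est hamiltonienne, sans bruit, et conserve l'impulsion. Pour une loi du d\'esordre explicite et ind\'ependante de $N$, nous montrons que la conductivit\'e thermique stationnaire v\'erifie $c\ln N\le\kappa_N\le C\ln N$, en moyenne et avec une probabilit\'e qui tend vers un.
\end{poliabstract}

\section{Introduction}

A two-dimensional solid which conserves momentum is expected to violate Fourier's law in a marginal way: the thermal conductivity $\kappa_N$ of a sample of side $N$ should grow like $\ln N$ (see \cite{LLP}, \cite{BLR} for reviews). The kinetic explanation is short. If long waves travel with finite speed and are scattered at a rate proportional to $|k|^2$, then Peierls' formula gives $\kappa\sim\int d^2k\,|k|^{-2}$, and the size of the sample cuts off the divergence.

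This picture has been made rigorous when the scattering is produced by a noise added to the equations of motion. For a harmonic lattice with random conservative collisions, the Green--Kubo formula diverges logarithmically \cite{BBO}, and a linear Boltzmann equation holds in the weak noise limit \cite{BOS}. Basile \cite{Ba} proved that in dimension two this equation leads to a diffusion under the scaling $(N\ln N)^{1/2}$. It is natural to ask whether a mechanical system can produce the logarithm by itself.

Without bulk noise much less is known. Ordered harmonic crystals are ballistic \cite{RLL}. For chains with random masses the size dependence of the current is understood \cite{CL}, \cite{Ve}, \cite{AH}, by transfer matrix methods. For disordered crystals in dimension two and three there are heuristic and numerical predictions \cite{CKR}, and a kinetic limit for vanishing disorder \cite{LS}. For the related Anderson model, diffusion has been proved at weak disorder on time scales polynomially longer than the kinetic one \cite{ESY}, \cite{BDH}. Pure point spectrum in the plane has recently been announced \cite{OA}. These results do not give the order of $\kappa_N$. For that one must bound the transmission of every frequency, including those for which the disorder is strong and the sample is arbitrarily many mean free paths long.

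Here we prove that $\kappa_N$ is of order $\ln N$ for a Hamiltonian crystal with fixed disorder. To our knowledge this is the first derivation of the logarithmic law from a dynamics which is deterministic in the bulk. Each atom carries a few side masses, a common caricature of the soft local modes of a glass. Their eigenfrequencies have a positive density at zero. A wave of frequency $\om$ is then scattered resonantly at a rate of order $\om^2$, the same rate that the noise produces in \cite{BOS}, \cite{Ba}. Its mean free path is $\om^{-2}$, and Ohm's law predicts a transmission of order $1/\om$ for $N^{-1/2}\ll\om\ll1$. The integral of $1/\om$ is the logarithm.

The proof has three steps. First, we choose the law of the side masses so that, at each frequency, their response is a mixture of Cauchy variables. The crystal is then a damped medium in which each absorbing channel has been closed by a mirror with a uniform random phase. Second, closing one channel acts in the mean as the star--mesh transformation of a resistor network, so that the energy of the network is a supermartingale. This gives the upper bound. Third, we estimate the drift of this supermartingale, which is due to interference. It is negligible for $\om\le N^{-1/2+a}$, with a fixed $a>0$, and these frequencies already contribute a multiple of $\ln N$.

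Several ingredients have a history. The equivalence between Cauchy disorder and damping, for averages of one Green function, is due to Lloyd \cite{Ll}. Networks of absorbing channels are the self-consistent reservoirs of \cite{BRV} and the voltage probes of \cite{Bu}; for closed stubs see \cite{BM}. The work closest to our second step is that of Sabot \cite{Sa}. He attaches conductances of the same form to the Anderson model with Cauchy potential, and observes that its Brownian interpolation resembles that of the $\mathbb H^{2|2}$ model. Elimination in random order is treated as a martingale in \cite{KS}. Square root cancellation in operator norms and $\ell^4$ bounds on the Green function are central in \cite{BDH}, and our $\ell^4$ estimate follows Zygmund's argument \cite{Zy}.

The result has limits. The forces are linear, and the proof uses the particular law of the side masses. Our two constants do not match, so we do not prove that $\kappa_N/\ln N$ converges.

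\section{The model}

Let $\Lambda=\{1,\dots,N\}\times\Z/N\Z$, with $N\ge3$. We denote by $\partial_-$ and $\partial_+$ the faces $x_1=1$ and $x_1=N$, by $\partial$ their union, and by $-\Delta=\nabla^*\nabla$ the graph Laplacian. Fix an integer $n\ge5$. The atom at $x$ carries $n$ side masses, and the Hamiltonian is
\begin{equation}\label{H}
\sum_x\frac{p_x^2}{2m_x}+\frac12\sum_{\{x,y\}:\,x\sim y}(q_x-q_y)^2
+\sum_x\sum_{j=1}^n\Big[\frac{p_{xj}^2}{2\mu_{xj}}+\frac{\mu_{xj}\Omega_{xj}^2}{2}(q_{xj}-q_x)^2\Big].
\end{equation}
It is invariant under a common translation of all the displacements, so momentum is conserved. The parameters come from three independent i.i.d.\ families:
\begin{itemize}
\item $m_x$ has any law on a compact interval $[1,m_+]$;
\item $\Omega_{xj}$ has density $\frac2\pi(1+\Omega^2)^{-1}$ on $(0,\infty)$;
\item $r_{xj}$ has any law on a compact subset of $(0,\infty)$, and $\mu_{xj}=r_{xj}/(1+\Omega_{xj}^2)$.
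\end{itemize}
All masses and spring constants are bounded. The laws of $m_x$ and $r_{xj}$ may be degenerate, and $r_{xj}$ may be as small as one wishes.

The atoms of $\partial_\pm$ feel the additional force $-\nu\dot q_x+\sqrt{2\nu T_\pm}\,\dot w_x$, where $\nu>0$, $T_-\ne T_+$, and the $w_x$ are independent Wiener processes.

Almost surely the $\Omega_{xj}$ are distinct. A normal mode which vanishes on $\partial$ is then zero. Indeed at most one side mass is resonant, and the equations propagate the zeros layer by layer from both faces up to its site. Hence velocities and elongations have a unique stationary law. Let $J_N$ be the total stationary energy current and $\kappa_N=J_N/(T_--T_+)$. In dimension two this is the thermal conductivity. Solving the linear equations by Fourier transform in time gives the usual formula \cite{CL}, \cite{CKR}
\begin{equation}\label{landauer}
\kappa_N=\frac1{2\pi}\int_0^\infty\cT_N(\om)\,d\om,\qquad
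\cT_N(\om)=4\nu^2\om^2\sum_{x\in\partial_-}\sum_{y\in\partial_+}|\cG_{xy}(\om)|^2,
\end{equation}
where
\[
\cG=\big(-\Delta-\om^2(m+h)-i\om\nu\mathbf 1_\partial\big)^{-1},\qquad
h_x(\om)=\sum_j\frac{\mu_{xj}\Omega_{xj}^2}{\Omega_{xj}^2-\om^2}.
\]

Let $\zeta=(1-i\om)^{-2}$. Let the $\rho_x$ be independent copies of $\sum_j\mu_{xj}$ and the $X_x$ standard Cauchy variables, all independent of each other and of $m$.

\begin{lemma}\label{cauchy}
For each $\om>0$, $h_x(\om)$ has the law of $\rho_x(\Re\zeta+X_x\Im\zeta)$.
\end{lemma}

The proof is in Section \ref{details}. The variable $\rho_x$ is bounded, and $\Pro[\rho_x<t]\le Ct^{n/2}$. In particular $\E\rho_x^{-9/4}<\infty$, which is our only use of $n\ge5$.

The lemma suggests that we consider the \emph{damped medium}
\[
G=\big(-\Delta-\om^2(m+\zeta\rho)-i\om\nu\mathbf 1_\partial\big)^{-1}=(H_0-i\Gamma)^{-1},
\]
with $H_0$ real symmetric and $\Gamma$ positive and diagonal. We split $\Gamma$ among \emph{ports}. The set $\cA$ contains one port at each site $x$, of strength
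\[
\gamma_x=\om^2\rho_x\Im\zeta=\frac{2\om^3\rho_x}{(1+\om^2)^2}.
\]
The set $\cB$ contains one port at each site of $\partial$, of strength $\om\nu$. For two ports $a,b$, let $G_{ab}$ be the entry of $G$ at their sites. Since $\Im G=G^*\Gamma G=G\Gamma G^*$, the matrix
\[
S_{ab}=\mathbf 1_{\{a=b\}}+2i\sqrt{\gamma_a\gamma_b}\,G_{ab}
\]
is symmetric and unitary. In particular $\|\Gh G\Gh\|\le1$.

Any symmetric unitary matrix defines a resistor network. Its conductances and degrees, and the energy and currents of a potential $u$, are
\begin{gather*}
c_{ab}=|S_{ab}|^2,\qquad d_a=\sum_{b\ne a}c_{ab}=1-|S_{aa}|^2,\\
\cE(u)=\frac12\sum_{a,b}c_{ab}(u_a-u_b)^2,\qquad I_a=\sum_bc_{ab}(u_b-u_a).
\end{gather*}
To \emph{close} the port $y$ with phase $\phi$ means to replace $S$ by
\begin{equation}\label{close}
S'_{ab}=S_{ab}+\tau S_{ay}S_{yb}\quad(a,b\ne y),\qquad \tau=(e^{i\phi}-S_{yy})^{-1}.
\end{equation}
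The matrix $S'$ is symmetric and unitary: it gives the output at the other ports when the output at $y$ is fed back into $y$ with the factor $e^{-i\phi}$. We write $\cE^{\rm cl}(u)$ for the energy after all the ports of $\cA$ have been closed, in a uniformly random order and with independent uniform phases.

By the rank one resolvent formula, replacing the term $-i\gamma_y$ in $G^{-1}$ by $-\gamma_yX_y$ changes $S$ according to \eqref{close}, with $e^{i\phi}=-(1-iX_y)/(1+iX_y)$. This phase is uniform. All the intermediate operators are invertible, because a vector in their kernel vanishes on $\partial$, and hence everywhere. Call $u:\cA\cup\cB\to[0,1]$ \emph{admissible} if it equals $1$ on the ports of $\cB$ in $\partial_-$ and $0$ on those in $\partial_+$. Lemma \ref{cauchy} shows that, for each $\om>0$ and each admissible $u$,
\begin{equation}\label{rep}
\cT_N(\om)\ \text{ has the same law as }\ \cE^{\rm cl}(u).
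\end{equation}

Finally, replacing $m_x,\rho_x$ by their means $\bar m,\bar\rho$ gives the \emph{homogeneous medium}, whose quantities carry a star. We put
\[
\cC_N(\om)=\min\{\cE_*(u):u\text{ admissible}\}.
\]
This is the conductance of a deterministic network. It describes a phonon which flies freely between incoherent collisions, and it is the lattice counterpart of the stationary linear Boltzmann equation.

\section{Main results}

The constants below depend only on $n$, $\nu$ and the laws of $m_x$ and $r_{xj}$.

\begin{theorem}\label{main}
There exist $0<c<C<\infty$ such that
\[
\lim_{N\to\infty}\Pro\big[c\ln N\le\kappa_N\le C\ln N\big]=1,
\]
and $c\ln N\le\E\kappa_N\le C\ln N$ for all large $N$.
\end{theorem}

The lower bound comes from a more precise statement: the kinetic description remains valid well beyond the mean free path.

\begin{theorem}\label{kinetic}
There exist $K_0<\infty$ and $b\in(0,1)$ such that, for $N$ large and $K_0N^{-1/2}\le\om\le N^{-1/3}$,
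\[
\cC_N(\om)\ge\frac c\om,\qquad
\E\big|\cT_N(\om)-\cC_N(\om)\big|\le\frac C\om\,(N\om^2)^2\,\om^b .
\]
\end{theorem}

The quantity $N\om^2$ is the size of the sample in mean free paths. The relative error is small as long as $N\om^2\ll\om^{-b/2}$.

\section{Sketch of the proof}

We deduce the theorems from one proposition and three lemmas. The first lemma is proved at once, and the other proofs are postponed to Sections \ref{details} and \ref{abstract}. We write $\|\cdot\|$ for the operator norm of a matrix and $\|\cdot\|_p$ for its Schatten norms.

For a symmetric unitary matrix indexed by $\cA\cup\cB$ and a potential $u$, set
\[
D=\sum_{a\in\cA}d_a,\qquad Y=\sum_{a\in\cA}|I_a|,\qquad
\Phi=\sum_{a\ne b\in\cA}c_{ab}\min\Big\{1,\frac{c_{ab}}{d_ad_b}\Big\}.
\]
Thus $Y$ measures how far $u$ is from being harmonic, and $\Phi$ measures the weight of the large entries of $S$.

\begin{proposition}\label{comparison}
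There are universal constants $C,\beta$ with the following property. Let $S$ be a deterministic symmetric unitary matrix, let $0\le u\le1$ and $\ell=\ln(|\cA|+2)$. Then
\[
\cE^{\rm cl}(u)=\cE(u)-\cL+\cM,\qquad \cL\ge0,\quad \E\cM=0,\quad \E\cM^2\le C\ell\,\cE(u),
\]
and for every $\theta\in(0,1)$
\begin{equation}\label{drift}
\E\cL\le C\ell^3\big(1+Y+\theta D+\theta^{-\beta}\Phi\big).
\end{equation}
\end{proposition}

We always apply it conditionally on $(m,\rho)$.

\subsection{The upper bound in Theorem \ref{main}}

Very low and high frequencies are controlled by a sum rule.

\begin{lemma}\label{sumrule}
Let $F$ be $\cG$ or $G$, as a function of $\om$ at fixed disorder. For all $x$ and $s>0$,
\[
\int_0^\infty\frac{\om\Im F_{xx}(\om)}{\om^2+s^2}\,d\om\le\pi\,(-\Delta+s^2)^{-1}_{xx},
\qquad\int_0^\infty\om\Im F_{xx}(\om)\,d\om\le\pi .
\]
\end{lemma}

\begin{proof}
The functions $\om h_x(\om)$ and $\om\zeta=-(\om+2i-1/\om)^{-1}$ map the upper half plane into itself. So $F^{-1}/\om$ has negative imaginary part there, and $\om F_{xx}$ is a Herglotz function. By its Poisson representation the first integral is at most $\pi F_{xx}(is)$, and $F(is)^{-1}\ge-\Delta+s^2$. For the second bound, multiply by $s^2$ and let $s\to\infty$.
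\end{proof}

Let $u$ be the linear potential $u(x)=(N-x_1)/(N-1)$, which is admissible, and let $\sJ=[-\Delta,u]$. Since $[u,G]=G\sJ G$,
\begin{equation}\label{kubo}
\cE(u)=2\|\Gh G\sJ G\Gh\|_2^2 .
\end{equation}
We write $L=\ln(1/\om)$.

\begin{lemma}\label{upper}
There exist $\om_0>0$ and $K_0<\infty$ such that, for $K_0N^{-1/2}\le\om\le\om_0$, the linear potential satisfies $\cE(u)\le C/\om+Z$, with $Z\ge0$ and $\E Z\le CL^6$.
\end{lemma}

Put $s=K_0N^{-1/2}$ and split the integral \eqref{landauer} at $s$ and $\om_0$.

For the low frequencies we use $\cT_N\le4\nu\om\sum_{x\in\partial_-}\Im\cG_{xx}$. By Lemma \ref{sumrule}, for every realization of the disorder,
\[
\int_0^s\cT_N\,d\om\le CNs^2\max_x(-\Delta+s^2)^{-1}_{xx}\le C\ln N .
\]

For $s\le\om\le\om_0$, formula \eqref{rep}, Proposition \ref{comparison} and Lemma \ref{upper} give
\[
\E\big(\cT_N-C/\om\big)_+\le\E Z+\E|\cM|\le CL^6+C(\om^{-1}\ln N)^{1/2}.
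\]

For $\om\ge\om_0$ we have $\Gamma_x^{-1}\le C\om/\rho_x$. Using $\|\Gh G\Gh\|\le1$ in \eqref{kubo},
\[
\cE(u)\le2\|\Gamma^{-1/2}\sJ G\Gh\|_2^2\le\frac C{N^2}\sum_{x\sim y}\frac{\om\Im G_{yy}}{\rho_x}.
\]
Since $\E\cT_N\le\E\cE(u)$, Lemma \ref{sumrule} yields $\E\int_{\om_0}^\infty\cT_N\,d\om\le C\,\E\rho_x^{-1}$.

Altogether $\kappa_N\le C\ln N+W$, with $W\ge0$ and $\E W\le C(\ln N)^{1/2}$. Both upper bounds follow.

\subsection*{Remark.} Momentum conservation is responsible for the divergence. If a fixed pinning term $\frac\lambda2\sum_xq_x^2$, $\lambda>0$, is added to \eqref{H}, then $\|G\|\le C$ for small $\om$, and \eqref{kubo} gives $\cE(u)\le C\|\sJ\|_2^2\le C$. The estimate for the other frequencies is the one just given for $\om\ge\om_0$. Hence $\E\kappa_N$ stays bounded.

\subsection{Theorem \ref{kinetic} and the lower bound}

Now we take the potential which is harmonic for the homogeneous network.

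\begin{lemma}\label{lower}
Let $N$ be large and $K_0N^{-1/2}\le\om\le N^{-1/3}$. Then $\cC_N\ge c/\om$, and there is a deterministic admissible $u$ for which the damped medium satisfies
\[
\E\big[D+\cE(u)\big]\le CL\,N^2\om^3,\qquad
\E\big[\Phi+Y+|\cE(u)-\cC_N|\big]\le C\om^{1/30}N^2\om^3 .
\]
\end{lemma}

In this range $\ell\le CL$ and $N^2\om^3\ge1/\om$. Apply Proposition \ref{comparison} with $\theta=\om^{2b}$, where $2b(\beta+1)=1/30$. We obtain
\[
\E\cL\le CL^4\om^{2b}N^2\om^3,\qquad \E|\cM|\le CL\om^{1/2}N^2\om^3 .
\]
Together with \eqref{rep}, this proves Theorem \ref{kinetic}.

Let $a=b/20$, and integrate over $K_0N^{-1/2}\le\om\le N^{-1/2+a}$. Then
\[
\E\int|\cT_N-\cC_N|\,d\om\le CN^{4a+ab-b/2}\to0,\qquad
\int\cC_N\,d\om\ge c\,(a\ln N-\ln K_0).
\]
Since $\cT_N\ge0$, this gives the lower bounds in Theorem \ref{main}.

\section{Details}\label{details}

\subsection{Proof of Lemma \ref{cauchy}}

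Consider one side mass and write $\Omega=|t|$, with $t$ standard Cauchy. At $\om=is$, $s>0$, its contribution to $h_x$ is
\[
\frac{rt^2}{(1+t^2)(t^2+s^2)}=\frac r{(1+s)^2+(t-s/t)^2}.
\]
Boole's map $t\mapsto t-s/t$ preserves the upper half plane and the real line, and sends $i$ to $i(1+s)$. So $t-s/t$ has the law of $(1+s)t$, and the contribution has the law of $\mu/(1+s)^2$. Summing over $j$, we get
\[
\E e^{i\theta h_x(\om)}=\E e^{i\theta\rho_x\zeta(\om)}
\]
for $\om$ on the positive imaginary axis. Both sides are holomorphic in the upper half plane, so the identity holds there. For $\theta>0$ and $\om$ in the first quadrant, both integrands have modulus at most one, and we may let $\om$ tend to the positive real axis. Finally, for $\Im w>0$ and $\theta>0$, $e^{i\theta w}$ is the characteristic function of $\Re w+X\Im w$. \qed

\subsection{The homogeneous medium}

In the rest of this section $K_0N^{-1/2}\le\om\le\om_0$, with $\om_0$ small and $K_0$ large. Put $z=\om^2(\bar m+\bar\rho\zeta)$ and $\gamma=\Im z$. Then
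\[
\Re z\asymp\om^2,\qquad\gamma\asymp\om^3,\qquad\Gamma\le C\Gamma_*,\qquad\tr\Gamma_*\le C\gamma N^2 .
\]
For $0\le s\le1$ let $G_s=(G_*^{-1}-is)^{-1}$. We take the Fourier transform in $x_2$, with $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$. Define $\ve_k$ and $\xi_k$ by
\[
\ve_k=z+is-(2-2\cos k)=2-2\cos\xi_k,\qquad\Im\xi_k>0,\quad0<\Re\xi_k<\pi/2 .
\]
Since $2\sin(\xi_k/2)=\sqrt{\ve_k}$, we have $|\sin\xi_k|\asymp|\ve_k|^{1/2}$ and $\Im\xi_k\asymp\Im\sqrt{\ve_k}\ge c\om^2$.

The bath imposes the boundary condition $\psi_0=(1+i\om\nu)\psi_1$, and similarly at the other end. So for $x_1\le y_1$ the fibre of $G_s$ is
\begin{equation}\label{fibre}
g_k(x_1,y_1)=\frac{i\,e^{i\xi(y_1-x_1)}}{2\sin\xi}\,
\frac{(1+Re^{2i\xi(x_1-1)})(1+Re^{2i\xi(N-y_1)})}{1-R^2e^{2i\xi(N-1)}},
\qquad R=\frac{e^{i\xi}-1-i\om\nu}{1-e^{-i\xi}+i\om\nu},
\end{equation}
with $\xi=\xi_k$. Since $\Im(1-e^{-i\xi})\ge0$ and $|e^{i\xi}-1|\le|1-e^{-i\xi}|$, we have $|R|\le\sqrt2$. Also $N\Im\xi\ge cK_0^2$ is large. Therefore
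\[
|g_k(x_1,y_1)|\le C|\ve_k|^{-1/2}e^{-|x_1-y_1|\Im\xi_k}.
\]
Because $1/N\le\om^2/K_0^2$, the function $|\ve_k|$ changes by a bounded factor between consecutive values of $k$. So sums over $k$ can be estimated by integrals, and we get
\begin{equation}\label{sup}
|(G_s)_{xy}|\le C\int|\ve_k|^{-1/2}dk\le CL .
\end{equation}

From now on $g_k,\ve_k,\xi_k$ refer to $s=0$. The sum $\sum_{y_1}|g_k(x_1,y_1)|^2$ is at most $C\gamma^{-1}|\ve_k|^{-1/2}$ if $\Re\ve_k\ge0$, and at most $C|\ve_k|^{-3/2}$ otherwise. Moreover $\int|\ve_k|^{-3/2}dk\le C\om^{1/2}/\gamma$.

For $\om\le\vartheta\le1$ write $G_*=G^\flat+G^\sharp$, where $G^\flat$ contains the modes with $\Re\ve_k>\vartheta\om^2$. By Plancherel's identity,
\begin{equation}\label{l2}
\sum_y|(G_*)_{xy}|^2\le\frac C\gamma,\qquad\sum_y|G^\sharp_{xy}|^2\le\frac{C\vartheta^{1/2}}\gamma .
\end{equation}
We claim that
\begin{equation}\label{l4}
\sum_y|G^\flat_{xy}|^4\le C\vartheta^{-5/2}\om^{-2}\ln^2N .
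\end{equation}

The modes of $G^\flat$ fill an interval of length $O(\om)$. Fix $x$. By \eqref{fibre}, on each side of $x_1$ the function $g_k(x_1,\cdot)$ is a sum of two terms $\alpha_ke^{i\xi_kj}$. Here $|\alpha_k|\le C\vartheta^{-1/2}\om^{-1}$, and $j\ge0$ is the distance from $y_1$ to $x_1$ or to the face. For each term, expand the fourth power and sum over $y_2$ and over all $j\ge0$. The result is at most
\[
\frac C{\vartheta^2\om^4N^3}\sum_{k_1+k_2=k_3+k_4}\frac1{|\Xi|},\qquad
\Xi=\xi_{k_1}+\xi_{k_2}-\bar\xi_{k_3}-\bar\xi_{k_4},\qquad|\Xi|\ge c\om^2 .
\]
Let $\xi^0_k>0$ solve $2-2\cos\xi_k^0=\Re\ve_k$, so that $|\xi_k-\xi^0_k|\le C\vartheta^{-1/2}\om^2$. Differentiating twice the relation $\cos\xi^0_k+\cos k=\text{const}$ gives $(\xi^0)''\le-c/\om$. With $p=k_3-k_1$ and $q=k_4-k_1$, it follows that
\[
|\Xi|\ge c\vartheta^{1/2}\big(\om^2+|pq|/\om\big)\ge c\vartheta^{1/2}\om^{-1}(|p|+N^{-1})(|q|+N^{-1}).
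\]
There are at most $CN\om$ values of $k_1$. Summing over $p$ and $q$ gives \eqref{l4}.

\subsection{The fluctuations of $m$ and $\rho$}

We factorize $G_*$. Let $Q$ be the positive square root of the real symmetric matrix
\[
Q^2=1+\int_0^1\frac{\Im G_s}{\gamma+s}\,ds .
\]
We have $G_*=G_1-i\int_0^1G_s^2\,ds$ and $\|G_1\|\le1$. Both $G_s^*G_s$ and $G_sG_s^*$ are bounded by $\Im G_s/(\gamma+s)$. By Cauchy--Schwarz, $|\langle f,G_*g\rangle|\le\|Qf\|\|Qg\|$, that is,
\[
G_*=QUQ,\qquad U=U^T,\quad\|U\|\le1 .
\]

Let $\psi=G_s\nabla^*f$. The real and imaginary parts of $\langle\psi,G_s^{-1}\psi\rangle=\langle\nabla\psi,f\rangle$ give
\[
\|\nabla\psi\|^2\le C\om^2\|\psi\|^2+\|f\|\|\nabla\psi\|,\qquad(\gamma+s)\|\psi\|^2\le\|f\|\|\nabla\psi\|.
\]
Hence $\|\nabla G_s\nabla^*\|\le1+C\om^2/(\gamma+s)$. With \eqref{sup} we conclude that
\begin{equation}\label{Q}
\|Q\|^2\le C/\gamma,\qquad(Q^2)_{xx}\le CL^2,\qquad\|\nabla Q\|^2+\|\nabla G_*\nabla^*\|\le C/\om .
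\end{equation}

For random matrices indexed by $\Lambda$ we use the norms $\nn X_p=(N^{-2}\E\|X\|_p^p)^{1/p}$, which satisfy H\"older's inequality. By \eqref{Q},
\[
\nn Q_p\le CL\om^{-3/2+3/p},\qquad p\ge2 .
\]
Put $B=\Gh QU=\Gh G_*Q^{-1}$. Then $B^*B\le C\Im U$ and $\|B\|_2^2\le\tr(\Gamma Q^2)$, so
\begin{equation}\label{B}
\|B\|\le C,\qquad\nn B_4\le CL^{1/2}\om^{3/4}.
\end{equation}

\begin{lemma}\label{pert}
We have $\Gh(G-G_*)=\cR UQ$, with $\nn\cR_4\le CL^2\om^{5/4}$.
\end{lemma}

\begin{proof}
Write $G^{-1}=G_*^{-1}-V$. The entries $V_x=\om^2(m_x-\bar m+\zeta(\rho_x-\bar\rho))$ are independent, centered and bounded by $C\om^2$.

We use the noncommutative Khintchine inequality \cite{LP}, in the form obtained by symmetrization. If the $A_x$ are Hermitian matrices, the $v_x$ are independent centered variables in $[-1,1]$, and $2\le p<\infty$, then
\[
\E\Big\|\sum_xv_xA_x\Big\|_p^p\le C_p\Big\|\Big(\sum_xA_x^2\Big)^{1/2}\Big\|_p^p .
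\]
Take $A_x=Qe_xe_x^TQ$, so that $\sum_xA_x^2\le CL^2Q^2$. Treating real and imaginary parts separately, we find that $K=QVQ$ satisfies
\[
\nn K_p\le C_p\,\om^2L\nn Q_p\le C_pL^2\om^{1/2+3/p}.
\]
The expansion $G-G_*=\sum_{j=1}^5(G_*V)^jG_*+G(VG_*)^6$ gives the stated identity, with
\[
\cR=\sum_{j=1}^5BK(UK)^{j-1}+(\Gh G\Gh)(\Gamma^{-1/2}V)\,Q\,(UK)^5 .
\]
The $j$-th term has norm at most $C\nn K_{4j}^j\le CL^{2j}\om^{j/2+3/4}$. Since $\E\rho_x^{-9/4}<\infty$, we have $\nn{\Gamma^{-1/2}V}_{9/2}\le C\om^{1/2}$. As $\frac14=\frac29+\frac1{36}$, the last term has norm at most $C\om^{1/2}\|Q\|\,\nn K_{180}^5\le CL^{10}\om^{3/2}$.
\end{proof}

Since $\Gh(G-G_*)\Gh=\cR B^T$, the lemma and \eqref{B} give
\begin{equation}\label{HS}
\E\|\Gh(G-G_*)\Gh\|_2^2\le CL^5\om\,\gamma N^2 .
\end{equation}

\subsection{Proof of Lemma \ref{upper}}

For a horizontal edge, let $\mathsf P\psi$ be the product of $\nabla u$ and the mean of $\psi$ at its endpoints. On vertical edges let $\mathsf P\psi=0$. Then $\sJ=\nabla^*\mathsf P-\mathsf P^*\nabla$ and $\|\mathsf P\|\le2/N$. By \eqref{Q},
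\[
\|Q\sJ Q\|\le CN^{-1}\om^{-2},\qquad\nn{Q\sJ Q}_4\le CN^{-1}L\om^{-5/4}.
\]
By Lemma \ref{pert},
\[
\Gh G\sJ G\Gh=(B+\cR U)\,Q\sJ Q\,(B+\cR U)^T .
\]
The terms which contain $\cR$ have $\nn\cdot_2$ norm at most
\[
C\nn\cR_4\nn{Q\sJ Q}_4+\nn\cR_4^2\|Q\sJ Q\|\le CL^3/N .
\]
They produce the variable $Z$ in \eqref{kubo}. The remaining term is $\Gh G_*\sJ G_*\Gh$, and its Hilbert--Schmidt norm is at most
\[
CN^{-1}\|\Gh_*G_*\nabla^*\|\,\|G_*\Gh_*\|_2 .
\]
Here $\|\Gh_*G_*\nabla^*\|^2=\|\nabla\Im G_*\nabla^*\|\le C/\om$ by \eqref{Q}, and $\|G_*\Gh_*\|_2^2\le CN^2$ by \eqref{l2}. So this term contributes at most $C/\om$. \qed

\subsection{Proof of Lemma \ref{lower}}

The homogeneous network is invariant under vertical translations. By convexity there is a minimizer $u$ of $\cE_*$ which on $\cA$ depends only on $x_1$. Truncation shows that the constraint $0\le u\le1$ is not active. Hence $I^*_a=0$ for all $a\in\cA$.

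\emph{The conductance.} For $|k|\le\om/2$ we have $\Re\xi_k\asymp\om$, $\Im\xi_k\le C\om^2$ and
\[
R=\frac{\xi_k-\om\nu}{\xi_k+\om\nu}+O(\om),
\]
so that $|R|\le1-c$. By \eqref{fibre}, $|g_k(x_1,y_1)|\ge c/\om$ when $|x_1-y_1|\le6\om^{-2}$. For such $x_1,y_1$ Plancherel's identity gives $\sum_{y_2}|(G_*)_{xy}|^2\ge c/\om$.

Divide $\{1,\dots,N\}$ into $p\asymp N\om^2$ intervals of length between $\om^{-2}$ and $3\om^{-2}$. Let $\bar u_1,\dots,\bar u_p$ be the means of $u$ on them, and put $\bar u_0=1$, $\bar u_{p+1}=0$. The total conductance between adjacent intervals is at least $cN\gamma^2\om^{-5}$. Between a bath and the nearest interval it is at least $cN\gamma\om^{-2}$. Both are of order $N\om$, and Jensen's inequality gives
\[
\cC_N\ge cN\om\sum_{j=0}^p(\bar u_j-\bar u_{j+1})^2\ge\frac{cN\om}{p+1}\ge\frac c\om .
\]

\emph{Degrees, currents and energy.} By \eqref{sup}, $\|\Gh_*G_*\Gh_*\|_2^2=\tr(\Gamma_*\Im G_*)\le CL\gamma N^2$. With \eqref{HS} this gives $\E\sum_{a\ne b}c_{ab}\le CL\gamma N^2$, which bounds $\E D$ and $\E\cE(u)$.

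Put $v_a=\rho_a/\bar\rho$ on $\cA$ and $v_a=1$ on $\cB$. For $a\ne b$ let $\tilde c_{ab}=v_av_bc^*_{ab}=4\gamma_a\gamma_b|(G_*)_{ab}|^2$. By Cauchy--Schwarz and \eqref{HS},
\[
\E\sum_{a\ne b}|c_{ab}-\tilde c_{ab}|\le C\om^{1/3}\gamma N^2 .
\]
So in $Y$ and $\cE(u)$ we may replace $c$ by $\tilde c$. Since $I^*_a=0$,
\[
\tilde I_a=v_a\sum_{b\in\cA}(v_b-1)\,c^*_{ab}(u_b-u_a).
\]
By independence, \eqref{sup} and \eqref{l2},
\[
\E|\tilde I_a|\le C\Big(\sum_{b\in\cA\setminus\{a\}}(c^*_{ab})^2\Big)^{1/2}\le CL\gamma^{3/2}.
\]
The energy $\tilde\cE(u)$ has mean $\cC_N$. Changing one $v_a$ changes it by at most $Cd^*_a\le CL\gamma$, so its standard deviation is at most $CL\gamma N$. These errors are smaller than required.

\emph{The large entries.} Let $t\in(0,1)$. The pairs with $\min(d_a,d_b)\le t\gamma$ contribute at most $2t\gamma N^2$ to $\Phi$. For the other pairs, $c_{ab}/(d_ad_b)\le Ct^{-2}|G_{ab}|^2$. Put $f(w)=|w|^2\min(1,|w|^2)$, and note that $f(w+w')\le C(|w|^4+|w'|^2)$. Then
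\[
\Phi\le2t\gamma N^2+\frac C{t^2}\Big[\gamma^2\sum_{x,y}\big(|G^\flat_{xy}|^4+|G^\sharp_{xy}|^2\big)+\|\Gh(G-G_*)\Gh\|_2^2\Big].
\]
Take $\vartheta=\om^{1/5}$ and note that $\ln N\le3L$. By \eqref{l2}, \eqref{l4} and \eqref{HS}, the bracket has mean at most $C\om^{1/10}\gamma N^2$. The choice $t=\om^{1/30}$ completes the proof. \qed

\section{A comparison principle for randomly closed scattering matrices}\label{abstract}

In this section we prove Proposition \ref{comparison}. The lattice plays no role, and all constants are universal. A port of degree zero is decoupled and remains so. Terms which contain such ports are omitted.

\subsection{Closing one port}

Fix $y$. Write $s=S_{yy}$, $d=d_y$, and $t_a=S_{ay}$ for $a\ne y$. Let $S_0$ be $S$ with the row and the column $y$ removed. Then $S_0$ is a contraction, $\|t\|^2=d$ and $\bar S_0t=-s\bar t$. We denote by $\E_y$ the average over the phase $\phi$.

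Since $\tau=\sum_{j\ge1}e^{-ij\phi}s^{j-1}$,
\begin{equation}\label{tau}
\E_y\tau=0,\qquad\E_y|\tau|^2=1/d,\qquad|\tau|\le2/d .
\end{equation}
The inequality $|1-w|\ge|\arg w|/\pi$ for $|w|\le1$, applied to $w=se^{-i\phi}$, gives $\Pro[|\tau|>M]\le1/M$. In particular $\E_y|\tau|\le C\ln(2/d)$.

The truncated means satisfy $|\E_y[\tau;|\tau|\le M]|\le2$ for every $M$. This is clear if $|s|\le1/2$. Otherwise write $s\tau=w/(1-w)$. The imaginary part cancels under $w\to\bar w$. The real part is centered and at least $-1/2$, so its modulus has mean at most $1$.

Let $g:\mathbb C\to\mathbb R$ be bounded together with its first two derivatives. Taylor's formula, used directly or after splitting at $|\tau|=1/|\alpha|$, now gives
\begin{equation}\label{smooth}
|\E_y\,g(\sigma+\alpha\tau)-g(\sigma)|\le C\|g\|_{C^2}\min\{|\alpha|,|\alpha|^2/d\}.
\end{equation}

From \eqref{close} and \eqref{tau} we get the star--mesh rule $\E_yc'_{ab}=c_{ab}+c_{ay}c_{yb}/d$. Consequently
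\begin{equation}\label{mesh}
\E_y\cE'(u)=\cE(u)-\frac{I_y^2}d,\qquad\E_yI'_a=I_a+\frac{c_{ay}}dI_y,\qquad\E_yd'_a\le d_a .
\end{equation}

Let $\cL$ be the sum of the terms $I_y^2/d_y$ over all the closings, and let $\cM$ be the remaining martingale. The increment of $\cM$ is $\Re(\tau\alpha)+(|\tau|^2-1/d)\alpha'$, where
\[
\alpha=\sum_{a,b\ne y}\bar S_{ab}t_at_b(u_a-u_b)^2,\qquad
\alpha'=\frac12\sum_{a,b\ne y}c_{ay}c_{yb}(u_a-u_b)^2 .
\]
Put $p_y=\sum_ac_{ay}(u_a-u_y)^2\le d$. We may assume $u_y=0$ and expand the squares. The properties of $S_0$ then give $|\alpha|\le4p_y$ and $\alpha'\le dp_y$. By \eqref{tau}, the increment has variance at most $Cp_y^2/d\le Cp_y$.

Let $P=|\cA|$. We give the index $k$ to the stage at which $k$ ports of $\cA$ are still open. The next port $y$ is uniform among them, and $\sum_yp_y\le2\cE_k(u)$. Since $\E\cE_k(u)\le\cE(u)$, summing over $k$ gives $\E\cM^2\le C\ell\,\cE(u)$.

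It remains to prove \eqref{drift}. From now on, sums over $a,b,y$ run over the open ports of $\cA$ unless otherwise stated. By \eqref{mesh}, at stage $k$,
\begin{equation}\label{deg}
\E\sum_ad_a\le kD/P .
\end{equation}

\subsection{Large entries stay rare}

Let $\delta_a$ and $S^{\rm in}_{aa}$ be the initial values of $d_a$ and $S_{aa}$. Define
\[
\sigma_{ab}=\frac{S_{ab}}{\sqrt{\delta_a\delta_b}}\ \ (a\ne b),\qquad
\sigma_a=\frac{S_{aa}-S_{aa}^{\rm in}}{\delta_a},\qquad
w(\sigma)=\min(1,|\sigma|^2),\qquad w_{ab}=w(\sigma_{ab}).
\]
We call $a$ \emph{regular} if $|\sigma_a|\le1/4$. In that case $\delta_a/2\le d_a\le3\delta_a/2$.

Let $\varphi(\sigma)=|\sigma|^4/(1+|\sigma|^2)$. Let $\chi:\mathbb C\to[0,1]$ be smooth, with $\chi(0)=0$ and $\chi=1$ on $\{|\sigma|\ge1/4\}$. Set
\[
F=\sum_{a\ne b}\delta_a\delta_b\,\varphi(\sigma_{ab})\asymp\sum_{a\ne b}c_{ab}w_{ab},\qquad
\Psi=\sum_a\chi(\sigma_a)\,d_a .
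\]
Initially $F\le\Phi$ and $\Psi=0$. The total degree of the irregular ports is at most $\Psi$.

\begin{lemma}\label{gronwall}
At stage $k$ we have $\E(F+\Psi)\le(P/k)^C\,\Phi$.
\end{lemma}

\begin{proof}
It suffices to show that the mean increment of $F+\Psi$ on closing $y$, summed over $y$, is at most $C(F+\Psi)$. Discarding the terms which contain $y$ only decreases both quantities. Put
\[
e_y=\sum_{a\ne y}c_{ay}w_{ay}\ \text{ if $y$ is regular},\qquad e_y=d_y\ \text{ otherwise}.
\]
Then $\sum_ye_y\le C(F+\Psi)$.

We start with $\Psi$. We have $\chi(\sigma_a)d_a=d_a-\delta_ag_a(\sigma_a)$, where
\[
g_a(\sigma)=(1-\chi(\sigma))\big(1-2\Re(\bar S^{\rm in}_{aa}\sigma)-\delta_a|\sigma|^2\big)
\]
is bounded in $C^2$ uniformly in $a$. The increment of $\sigma_a$ is $\tau t_a^2/\delta_a$. By \eqref{smooth} and \eqref{mesh}, the mean increment of $\Psi$ is at most
\[
C\sum_{a\ne y}c_{ay}\min\Big\{1,\frac{c_{ay}}{\delta_ad_y}\Big\}\le Ce_y .
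\]

We turn to $F$. The increment of $\sigma_{ab}$ is $\eta=\tau\delta_y\sigma_{ay}\sigma_{yb}$. It is centered, and $\delta_a\delta_b\E_y|\eta|^2=c_{ay}c_{yb}/d_y$. Since $|\nabla^2\varphi|\le Cw$, the Taylor remainder is at most $C|\eta|^2(w_{ab}+w(\eta))$.

If $y$ is irregular, the mean increment of $F$ is therefore at most $Cd_y=Ce_y$. If $y$ is regular, then $|\tau\delta_y|\le4$, so $w(\eta)\le16(w_{ay}+w_{yb})$, and this part contributes at most $Ce_y$. We are left with
\[
\sum_{y\text{ regular}}\ \sum_{a,b}\frac{c_{ay}c_{yb}}{d_y}\,w_{ab},
\]
where $a,b,y$ are distinct. We split the terms into three groups.
\begin{itemize}
\item Those with $w_{ab}\le w_{ay}$ sum to at most $\sum_ye_y$.
\item Those with $b$ irregular sum to at most $\sum_{b\text{ irregular}}d_b\le\Psi$.
\item In the others $|\sigma_{ay}|<|\sigma_{ab}|$, and hence $c_{ay}/d_y\le2c_{ab}/\delta_b$. Since $\sum_yc_{yb}\le3\delta_b/2$, they sum to at most $3\sum_{a\ne b}c_{ab}w_{ab}\le CF$.
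\end{itemize}
So each step multiplies $\E(F+\Psi)$ by at most $1+C/k$.
\end{proof}

\subsection{The currents stay small}

By \eqref{close}, the fluctuation $N_a=I'_a-\E_yI'_a$ is
\[
N_a=2\Re(\tau t_af_a)+\Big(|\tau|^2-\frac1{d_y}\Big)c_{ay}\sum_{b\ne y}c_{yb}(u_b-u_a),
\qquad f_a=\sum_{b\ne y}\bar S_{ab}t_b(u_b-u_a).
\]
In these two sums $b$ also runs over $\cB$. Since $S_0$ is a contraction, $\sum_a|f_a|^2\le4d_y$. The bounds on $\tau$ give
\[
\E_yN_a^2\le C\frac{c_{ay}}{d_y}\big(|f_a|^2+c_{ay}\big),\qquad
\E_y|N_a|\le C\ln(2/d_y)\,|t_a|\big(|f_a|+|t_a|\big).
\]

Consider
\[
Y^\theta=\sum_a\big(I_a^2+\theta^2\delta_a^2\big)^{1/2},
\]
whose initial value is at most $Y+\theta D$. Each term is a $1$-Lipschitz function of $I_a$, with second derivative at most $1/(\theta\delta_a)$. By \eqref{mesh}, the mean increments of the currents add at most $|I_y|$ to $Y^\theta$. This is compensated by the removal of the term $a=y$. So the mean increment of $Y^\theta$ is at most
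\[
\sum_{a\ne y}\min\Big\{\E_y|N_a|,\ \frac{\E_yN_a^2}{\theta\delta_a}\Big\}.
\]

The ports $a$ with $c_{ay}\le\theta^2\delta_ad_y$ contribute at most $C\theta d_y$, by the second moment bound. Let $\Sigma_y$ be the sum of $c_{ay}$ over the other ports. By the first moment bound they contribute at most
\[
C\ln(2/d_y)(\Sigma_yd_y)^{1/2}\le C\ell\big(\theta d_y+\Sigma_y/\theta+P^{-2}\big),
\]
where the last term covers the case $d_y<P^{-2}$. If $y$ is regular, the ports counted in $\Sigma_y$ have $w_{ay}\ge\theta^2/2$. Hence $\sum_y\Sigma_y\le C\theta^{-2}(F+\Psi)$.

We average over $y$ and sum over the stages. By \eqref{deg} and Lemma \ref{gronwall}, there is a universal $\beta$ such that
\[
\E Y^\theta_k\le C\ell^2\big(1+Y+\theta D+\theta^{-\beta}\Phi\big)\qquad\text{for all }k\ge\theta P .
\]

Finally, $0\le u\le1$ implies $I_y^2/d_y\le|I_y|\le d_y$. The closing at stage $k$ therefore contributes to $\E\cL$ at most $\E Y^\theta_k/k$, and by \eqref{deg} also at most $D/P$. Using the first bound for $k\ge\theta P$ and the second for $k<\theta P$, we obtain \eqref{drift}. \qed

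\begin{thebibliography}{99}

\bibitem{AH} O. Ajanki, F. Huveneers, Rigorous scaling law for the heat current in disordered harmonic chain, Comm. Math. Phys. 301 (2011).

\bibitem{Ba} G. Basile, From a kinetic equation to a diffusion under an anomalous scaling, Ann. Inst. H. Poincar\'e Probab. Statist. 50 (2014).

\bibitem{BBO} G. Basile, C. Bernardin, S. Olla, Thermal conductivity for a momentum conservative model, Comm. Math. Phys. 287 (2009).

\bibitem{BOS} G. Basile, S. Olla, H. Spohn, Energy transport in stochastically perturbed lattice dynamics, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{BM} C. W. J. Beenakker, B. Michaelis, Stub model for dephasing in a quantum dot, J. Phys. A 38 (2005).

\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{BRV} M. Bolsterli, M. Rich, W. M. Visscher, Simulation of nonharmonic interactions in a crystal by self-consistent reservoirs, Phys. Rev. A 1 (1970).

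\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in Mathematical Physics 2000, Imperial College Press.

\bibitem{Bu} M. B\"uttiker, Role of quantum coherence in series resistors, Phys. Rev. B 33 (1986).

\bibitem{CL} A. Casher, J. L. Lebowitz, Heat flow in regular and disordered harmonic chains, J. Math. Phys. 12 (1971).

\bibitem{CKR} A. Chaudhuri, A. Kundu, D. Roy, A. Dhar, J. L. Lebowitz, H. Spohn, Heat transport and phonon localization in mass-disordered harmonic crystals, arXiv:0902.3350.

\bibitem{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, Quantum diffusion for the Anderson model in the scaling limit, Ann. Henri Poincar\'e 8 (2007).

\bibitem{KS} R. Kyng, S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, FOCS 2016.

\bibitem{LLP} S. Lepri, R. Livi, A. Politi, Thermal conduction in classical low-dimensional lattices, Phys. Rep. 377 (2003).

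\bibitem{Ll} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, J. Phys. C 2 (1969).

\bibitem{LS} J. Lukkarinen, H. Spohn, Kinetic limit for wave propagation in a random medium, Arch. Ration. Mech. Anal. 183 (2007).

\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, C. R. Acad. Sci. Paris 303 (1986).

\bibitem{OA} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026).

\bibitem{RLL} Z. Rieder, J. L. Lebowitz, E. Lieb, Properties of a harmonic crystal in a stationary nonequilibrium state, J. Math. Phys. 8 (1967).

\bibitem{Sa} C. Sabot, On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential, arXiv:2611.27863.

\bibitem{Ve} T. Verheggen, Transmission coefficient and heat conduction of a harmonic chain with random masses, Comm. Math. Phys. 68 (1979).

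\bibitem{Zy} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
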